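\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}{Remark}
\newcommand{\mc}{\mathcal}
\newcommand{\mb}{\mathbb}
\newcommand{\e}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\bl}{\boldsymbol{\ell}}
\renewcommand{\bar}{\overline}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{On multiplicative functions with multiplicative Fourier transform}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The finite Fourier transform of a primitive Dirichlet character is again multiplicative. We prove an inverse theorem for this property. If the transform modulo $N$ of a bounded multiplicative function $f$ has any fixed positive correlation with another such function, then $f$ pretends to be a twisted Dirichlet character of an explicitly restricted modulus. The functions may be complex-valued, and $N$ is arbitrary. More generally, we show that multiplicative coefficients can attain Vinogradov's bound for bilinear exponential sums, up to a constant, only if they are pretentious. Combined with the recent zero-free half-plane for Dirichlet $L$-functions, this gives
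$$
\sum_{m,n<N}\mu(m)\mu(n)e(mn/N)=o(N^{3/2}).
$$
The main step is an inverse theorem for two-point correlations that is uniform in the function and in all shifts up to the length of the sum.
\end{abstract}
\maketitle

\section{Introduction and main results}
Let $\mc M$ be the class of multiplicative functions $f:\mb N\to\mb C$ with $|f|\le 1$. For an integer $N\ge2$, prime or not, put\footnote{We write $e(t):=e^{2\pi it}$, and $\|t\|$ is the distance from $t$ to the nearest integer.}
$$
S_f(a):=\sum_{1\le n<N}f(n)e(an/N),\qquad a\pmod N.
$$
A primitive character $\chi$ modulo $N$ satisfies
\begin{equation}\label{eq:gauss}
S_\chi(a)=\bar\chi(a)S_\chi(1),\qquad |S_\chi(1)|=\sqrt N.
\end{equation}
Thus both $\chi$ and its Fourier transform are multiplicative, up to a scalar. We are interested in whether anything other than a character can behave in this way.

For functions taking values in roots of unity, exact converses to \eqref{eq:gauss} were obtained by Bober and Goldmakher \cite{BG} and by Hiary and Saraeb \cite{HS}. Mangerel \cite{Man} proved a stable converse. He showed that if $N$ is prime, $f\in\mc M$ is $\pm1$-valued and, for some signs $g(p)$,
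$$
\frac1N\sum_{a\pmod N}|S_f(ap)-g(p)S_f(a)|^2=o(N)
$$
uniformly over primes $p\le N^c$ with $c>1/4$, then $f$ agrees with a real character at almost all $n<N$. He asked how far the symmetry can be weakened, and left open the cases of complex values and of composite moduli.

All of these results require an identity that holds exactly or nearly so. Here we assume only a positive correlation. By Plancherel's theorem, $|\sum_{a<N}g(a)S_f(a)|\le N^{3/2}$ for all $f,g\in\mc M$, and we ask when this bound is attained up to a constant factor.

We say that $f$ is \emph{$(q,C)$-pretentious at scale $X$} if there are a character $\chi$ modulo $q$ and a real number $|t|\le CX/q$ such that
\begin{equation}\label{eq:pret}
\sum_{\substack{p\le X\\ p\nmid q}}\frac{1-\mathrm{Re}\,f(p)\bar\chi(p)p^{-it}}{p}\le C.
\end{equation}

\begin{thm}\label{thm:gauss}
For every $\delta>0$ there is a $C$ with the following property. Let $N\ge2$ and $f,g\in\mc M$, and suppose that
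$$
\Big|\sum_{1\le a<N}g(a)S_f(a)\Big|\ge\delta N^{3/2}.
$$
Then $f$ is $(q,C)$-pretentious at scale $N$ for some positive integer $q=iN+j$, where $i,j$ are integers with $|i|,|j|\le C$. By symmetry, the same is true of $g$.
\end{thm}

It is proved in \cite{QRH} that no Dirichlet $L$-function vanishes in the half-plane $\mathrm{Re}(s)>7/8$. We use this only to see that the M\"obius and Liouville functions are not pretentious.

\begin{cor}\label{cor:liou}
Let $f$ be $\mu$ or $\lambda$. As $N\to\infty$ through all integers,
$$
\sup_{g\in\mc M}\Big|\sum_{1\le m,n<N}f(m)g(n)e(mn/N)\Big|=o(N^{3/2}).
$$
\end{cor}

For comparison, when $f=g=\mu$ and $N$ is prime, expanding in characters and applying the generalised Riemann hypothesis to both factors gives only $O(N^{3/2+\e})$.

\subsection{An extension to all frequencies}
For $\alpha\in\mb R$ and $M,N\ge1$ set
$$
\mc N:=|\{h\in\mb Z:\ |h|\le M,\ \|h\alpha\|\le1/N\}|.
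$$
For arbitrary coefficients bounded by $1$ one has
\begin{equation}\label{eq:vino}
\sum_{m\le M}\sum_{n\le N}a_mb_ne(\alpha mn)\ll N\sqrt{M\mc N}.
\end{equation}
If $|\alpha-u/v|\le v^{-2}$ with $(u,v)=1$ then $\mc N\ll(M/v+1)(v/N+1)$, and \eqref{eq:vino} becomes the familiar Type II estimate of Vinogradov. Theorem \ref{thm:gauss} is a special case of an inverse theorem for this inequality.

\begin{thm}\label{thm:bil}
For every $\delta>0$ there is a $C$ with the following property. Let $\alpha\in\mb R$, $M\ge1$, $N\ge C$ and $f,g\in\mc M$, and suppose that
$$
\Big|\sum_{m\le M}\sum_{n\le N}f(m)g(n)e(\alpha mn)\Big|\ge\delta N\sqrt{M\mc N}.
$$
Then there is a positive integer $q\le CM$ with $\|q\alpha\|\le C/N$ such that $f$ is $(q,C)$-pretentious at scale $M$.
\end{thm}

The case $M=1$ is Daboussi's theorem that $\sum_{n\le N}g(n)e(n\alpha)$ is small unless $\alpha$ is close to a rational with bounded denominator.

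\subsection{Correlations with large shifts}
Extend each $f\in\mc M$ to $\mb Z$ by $f(-n):=f(n)$ and $f(0):=0$. We deduce Theorem \ref{thm:bil} from the following result, in which it is essential that $f$ and $h$ may vary with $X$.

\begin{thm}\label{thm:corr}
For all $\delta>0$ and $r,s\in\mb N$ there is a $C$ with the following property. Let $f\in\mc M$, let $h$ be an integer with $1\le|h|\le X$, and let $I\subseteq[-X,X]$ be an interval. If
$$
\Big|\sum_{\substack{m\in I,\ m'\in\mb Z\\ sm'-rm=h}}f(m)\bar{f(m')}\Big|\ge\delta X,
$$
then $f$ is $(d|h|,C)$-pretentious at scale $X$ for some positive integer $d\le C$.
\end{thm}

This yields a form of Mangerel's theorem for complex values and all moduli, with a single dilation and a sharp threshold. It also applies to pairs of functions.

\begin{cor}\label{cor:dil}
Let $\delta>0$ and let $b\ge2$ be an integer. There is a $C$ such that the following hold.\\
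(a) Let $N\ge 2$, let $f:\mb N\to S^1$ be multiplicative and let $z\in S^1$. If
$$
\frac1N\sum_{a\pmod N}|S_f(ab)-zS_f(a)|^2\le\Big(2-\frac2b-\delta\Big)N,
$$
then $f$ is $(dN,C)$-pretentious at scale $N$ for some $d\le C$.\\
(b) Let $f,g\in\mc M$ and $1\le|h|\le X$. If $|\sum_{n\le X}g(n)f(n+h)|\ge\delta X$, then $f$ is $(d|h|,C)$-pretentious at scale $X$ for some $d\le C$.
\end{cor}

\subsection{Remarks on the main results}
\begin{rem}
Two special cases of Corollary \ref{cor:dil}(b) are known. For fixed functions and fixed $h$ it is the binary corrected Elliott conjecture, proved by OpenAI \cite{Two}; see Lichtman \cite{Lic} for strong bounds in the case of $\mu$. For $f=g=\lambda$ and $h=-X$ it gives, with \cite{QRH}, the Corr\'adi--K\'atai conjecture $\sum_{n<N}\lambda(n)\lambda(N-n)=o(N)$, a proof of which is reported in \cite[App.~D.1]{MCM}. We do not use these results.
\end{rem}

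\begin{rem}
Let $\mc F$ be the unitary Fourier transform on $\mb Z/N\mb Z$, and regard $\lambda|_{[0,N)}$ as a vector. The Corr\'adi--K\'atai conjecture says that $\langle\mc F^2\lambda,\lambda\rangle=o(N)$, and Corollary \ref{cor:liou} gives $\langle\mc F^{\pm1}\lambda,\lambda\rangle=o(N)$. Since $\mc F^4=1$, each of the four eigenspaces of $\mc F$ carries asymptotically one quarter of the $\ell^2$ mass of $\lambda$.
\end{rem}

\begin{rem}
The constant $2-2/b$ in Corollary \ref{cor:dil}(a) is optimal, since the proof shows that the left side is $(2-2/b+o(1))N$ when $f=\lambda$ and $z=\lambda(b)$. On the other hand, our results are qualitative, and their conclusion is \eqref{eq:pret} rather than pointwise agreement with a character. We also do not prove that the characters attached to $f$ and $g$ in Theorem \ref{thm:gauss} can be taken to be equal.
\end{rem}

\begin{rem}
The passage from the shift $h$ to the shifts $ph$ is due to Tao \cite{Tao}. The spectral treatment of the resulting graph is due to Helfgott and Radziwi\l\l\ \cite{HR}, and was developed by Pilatte \cite{Pil}. From OpenAI \cite{Two,WD} we take the idea of attaching lists of auxiliary primes to the vertices, so that different scales can be compared. As explained in \cite[Sec.~2]{Lic}, such lists also make it unlikely that a walk meets a prime twice. We add a symmetrisation argument (Lemma \ref{lem:sym}), which replaces the centred divisibility conditions by random signs. After this, no classification of closed walks is needed, and the size and factorisation of $h$ play no part.
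\end{rem}

\section{From multiples of a prime to all integers}
Let $X$ be large and $1\le|h|\le X$. We fix the parameters
$$
L:=(\log X)^{1/100},\qquad J:=\lfloor L^{10}\rfloor,\qquad k:=\lfloor L^{15}\rfloor,\qquad D:=2^k,
$$
and the sets of primes
$$
\mc P:=\{p\nmid h:\ L<\log p\le L^2\},\qquad \mc Q:=\{\ell:\ L^3<\log \ell\le L^4\}.
$$
Their reciprocal sums $\LL$ and $\LL'$ are both $\log L+o(1)$. We write $\omega_{\mc R}(n)$ for the number of primes of a set $\mc R$ that divide $n$. The goal of this section is the following.

\begin{prop}\label{prop:dec}
Let $I$ be an interval on which $|x|\asymp|x+h|\asymp X$. Let $F,G:\mb Z\to\mb C$ be bounded by $1$, and suppose there are $|a_\ell|,|b_\ell|\le1$ such that
$$
F(\ell n)=a_\ell F(n),\quad G(\ell n)=b_\ell G(n)\qquad(\ell\in\mc Q,\ \ell\nmid n).
$$
Then, uniformly in these data as $X\to\infty$,
$$
\Sigma:=\sum_{p\in\mc P}\frac1{pX}\sum_{n\in pI}F(n)G(n+ph)\Big(1_{p|n}-\frac1p\Big)=o(\LL).
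$$
\end{prop}
Here $pI$ is the dilate of the real interval $I$, and $n$ runs over all integers in it.

\subsection{Random residue classes}
We identify functions on a finite set with diagonal matrices.

\begin{lem}\label{lem:sym}
Let $V$ be a finite set and let $\varpi:V\to(0,\infty)$. For each $p\in\mc P$ let $\pi_p:V\to\mb Z/p\mb Z$ be a map and let $T_p$ be a Hermitian matrix indexed by $V$. Suppose that for all $x\in V$ and $p\in\mc P$,
\begin{enumerate}[(i)]
\item $T_p(x,y)=0$ unless $\pi_p(x)=\pi_p(y)$;
\item $\sum_y|T_p(x,y)|\le\varpi(x)$;
\item $\sum_{y:\,\pi_{p'}(y)=c}|T_p(x,y)|\le\varpi(x)/k$ for all $p'\in\mc P\setminus\{p\}$ and $c\pmod{p'}$.
\end{enumerate}
Choose classes $r_p\pmod p$ uniformly and independently, let $\xi_p$ be the indicator of $\pi_p^{-1}(r_p)$, and put
$$
A:=\sum_p\Big(\xi_p-\frac1p\Big)T_p,\qquad \Delta:=\varpi\Big(\LL+\sum_p\xi_p\Big),\qquad \tilde A:=\Delta^{-1/2}A\Delta^{-1/2}.
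$$
Then $\|\tilde A\|\le1$ always, and $\E\|\tilde A\|^{2k}\le5|\mc P||V|(16\LL^{-1/4})^k$.
\end{lem}

\begin{proof}
By (i), $\xi_p$ commutes with $T_p$, so $A$ is Hermitian. By (ii) we have $\sum_y|A(x,y)|\le\Delta(x)$, and Schur's test gives $\|\tilde A\|\le1$.

Let $\e_p$ be independent uniform signs, and put $B:=\sum_p\e_p\xi_pT_p$ and $\tilde B:=\Delta^{-1/2}B\Delta^{-1/2}$. We claim that for \emph{every} choice of the $r_p$,
\begin{equation}\label{eq:signed}
\E_\e\|\tilde B\|^{2k}\le\E_\e\tr(\Delta^{-1}B)^{2k}\le|V|\,4^k(3/\LL)^{k/2}.
\end{equation}
Consider the random walk that moves from $x$ to $y$ with label $p$ with probability $\xi_p(x)|T_p(x,y)|/\Delta(x)$, and stops with the remaining probability. Call a step \emph{repeated} if its label has been used earlier. Averaging over $\e$ removes from the trace all words in which some label occurs only once. So the middle term of \eqref{eq:signed} is at most the sum, over starting points, of the probability that at least $k$ of the first $2k$ steps are taken and repeated.

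From a point $y$, a given label $p'$ is used with probability at most $\xi_{p'}(y)/\LL$. Condition on the first $i-2$ steps, and suppose that they end at $x$ and use the set of labels $\mc H$. Since $|\mc H|\le2k$, (ii) and (iii) show that step $i$ is taken and repeated with probability at most
$$
\sum_p\frac{\xi_p(x)}{\Delta(x)}\sum_y|T_p(x,y)|\cdot\frac1\LL\Big(1+\sum_{p'\in\mc H\setminus\{p\}}\xi_{p'}(y)\Big)\le\frac3\LL.
$$
Among any $k$ repeated steps, at least $k/2$ have indices of the same parity. There are at most $4^k$ possible sets of such indices, and successive conditioning gives \eqref{eq:signed}.

To compare $A$ with $B$, define $\phi(H)$, for Hermitian $H$, to be the maximum of $0$ and the largest eigenvalue of $\varpi^{-1/2}H\varpi^{-1/2}$. This function is convex and subadditive. Put $\theta:=\LL^{-1/8}$, and let $\xi_p',\Delta'$ come from an independent copy of $(r_p)$. Then $\E\xi'_p=1/p$ and $\E\Delta'=2\LL\varpi$, so Jensen's inequality gives, for either sign,
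$$
\E\,\phi\big(\pm A-\theta(\Delta+2\LL\varpi)\big)\le\E\,\phi\Big(\pm\sum_p(\xi_p-\xi_p')T_p-\theta(\Delta+\Delta')\Big).
$$
Exchanging $r_p$ with $r_p'$ changes the sign of $\xi_p-\xi'_p$ and preserves $\Delta+\Delta'$. We may therefore insert the signs $\e_p$ on the right, and by subadditivity the right side is at most $2\E\,\phi(B-\theta\Delta)$. Now $\phi(B-\theta\Delta)$ vanishes if $\|\tilde B\|\le\theta$, and by (ii) it never exceeds $|\mc P|$.

On the other hand, $\Delta+2\LL\varpi\le3\Delta$ and $\Delta\ge\LL\varpi$. So if $\|\tilde A\|>4\theta$, then $\phi(\pm A-\theta(\Delta+2\LL\varpi))\ge\theta\LL\ge1$ for one of the two signs. By \eqref{eq:signed},
$$
\mb P(\|\tilde A\|>4\theta)\le4|\mc P|\,\mb P(\|\tilde B\|>\theta)\le4|\mc P||V|(4\sqrt3\,\LL^{-1/4})^k.
$$
As $(4\theta)^{2k}=(16\LL^{-1/4})^k$ and $\|\tilde A\|\le1$, the lemma follows.
\end{proof}

The residues of an integer of size $X$ modulo all of our primes are not independent. The next lemma, a form of Brun's pure sieve, is a sufficient substitute.

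\begin{lem}\label{lem:brun}
Let $t_1,\dots,t_{2k}\in\mb Z$. Let $\Phi(m)$ be bounded by $1$ and depend only on which of the relations $\ell\,|\,m+t_i$ hold, for $\ell\in\mc P\cup\mc Q$ and $i\le2k$. Then for every finite interval of integers $\mc I$,
$$
\sum_{m\in\mc I}\Phi(m)=|\mc I|\big(\E\Phi+O(e^{-k^3})\big)+O(X^{1/2}),
$$
where $\E$ refers to independent uniform residues modulo these primes.
\end{lem}

\begin{proof}
Let $S(m)$ be the set of distinct classes $-t_i\pmod\ell$ that contain $m$. By inclusion-exclusion, $\Phi(m)=\sum_{S'\subseteq S(m)}c(S')$ with $|c(S')|\le2^{|S'|}$. Put $R:=k^3$, and let $\Phi_R$ be the part of this sum with $|S'|<R$. Since $\binom si\le\binom sR\binom Ri$ for $i\le R\le s$, we have
$$
|\Phi(m)-\Phi_R(m)|\le4^R\binom{|S(m)|}R.
$$
Both $\Phi_R$ and this majorant are linear combinations of at most $(2ke^{L^4}+1)^R$ indicators of residue classes, with coefficients at most $4^R$. Their sums over $\mc I$ therefore differ from $|\mc I|$ times their means by at most $\exp(O(L^{49}))\le X^{1/2}$. The mean of the majorant is at most $(8k(\LL+\LL'))^R/R!\le e^{-R}$.
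\end{proof}

\subsection{A weighted graph}
A \emph{list} is a tuple $\bl=(\ell_1,\dots,\ell_{2J})\in\mc Q^{2J}$, and a \emph{pair} is a set of indices $e=\{i,i'\}$ with $i\le J<i'$. Write $\ell_e:=\ell_i\ell_{i'}$ and $\Pi(\bl):=\prod_i\ell_i$. Let $\nu(\ell):=1/(\ell\LL')$, a probability measure on $\mc Q$, and put $\nu(\bl):=\prod_i\nu(\ell_i)$. With $C_0$ a large absolute constant, we call a list \emph{good} if
\begin{enumerate}[(a)]
\item its entries are distinct;
\item for each integer $y\ge1$, at most $C_0J/(y\LL)$ entries satisfy $y<\log\ell_i\le y+1$;
\item for each $p\in\mc P$, no class modulo $p$ contains $\ell_e$ for more than $32$ pairs $e$.
\end{enumerate}

\begin{lem}\label{lem:good}
Fix two entries of a list, with distinct values, and choose the others independently according to $\nu$. Then the list is good with probability $1-o(1)$, uniformly in the fixed entries.
\end{lem}

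\begin{proof}
Condition (a) fails with probability $O(J^2e^{-L^3})$. The number of random entries counted in (b) has mean and variance $O(J/(y\LL))$. By Chebyshev's inequality, (b) fails with probability $\ll\sum_{y\le L^4}y\LL/J=o(1)$.

Every class modulo $p\in\mc P$ has $\nu$-measure $O(L^4/p)$. Hence, outside an event of probability $\ll J^6L^8\sum_{p\in\mc P}p^{-2}=o(1)$, there is no $p\in\mc P$ modulo which three random entries are congruent, or three disjoint pairs of random entries have congruent products. In that case the pairs $e$ with $\ell_e$ in a given class form a graph with degrees at most $4$ and with no five disjoint edges. Such a graph has at most $32$ edges.
\end{proof}

A \emph{vertex} is a triple $x=(\sigma,m,\bl)$, with $\sigma\in\{0,1\}$, $m\in\mb Z$ and $\bl$ good, such that
\begin{gather}
\text{every entry of $\bl$ divides $m$, and }\omega_{\mc Q}(m)\le2J+2\LL';\label{eq:V1}\\
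v:=m/\Pi(\bl)\text{ satisfies }L^3\le\log(X/|v|)\le2L^4.\label{eq:V2}
\end{gather}
Let $v^*$ be the largest power of $2$ not exceeding $|v|$. For a large constant $C_1$, set
$$
\varpi(x):=\frac{C_1\nu(\bl)}{\LL v^*\log(X/v^*)}.
$$
Given $p\in\mc P$ and a pair $e$, we join $x=(0,m,\bl)$ to $x'=(1,m',\bl')$ by an edge of type $(p,e)$ if the two lists agree outside $e$ and
\begin{equation}\label{eq:edge}
m'=m+phu,\qquad m/u\in pI,\qquad\text{where } u:=\prod_{i\notin e}\ell_i.
\end{equation}
We say that this edge \emph{lies over} $(p,n)$, where $n:=m/u$. Thus $n=\ell_ev$ and $n+ph=\ell'_ev'$. The \emph{weight} of the edge is
\begin{equation}\label{eq:kappa}
\kappa:=\frac1{pX(\LL')^4J^2}\prod_{i\notin e}\nu(\ell_i)\asymp\frac{\nu(\bl)}{|v|\LL^2J^2}\asymp\frac{\nu(\bl')}{|v'|\LL^2J^2}.
\end{equation}
Let $T_p(x,x')$ be the sum of $\kappa\prod_{i\in e}a_{\ell_i}b_{\ell'_i}$ over the edges from $x$ to $x'$ with prime $p$, and put $T_p(x',x):=\bar{T_p(x,x')}$. All other entries of $T_p$ are zero.

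\begin{lem}\label{lem:lift}
We have $\Sigma=\Sigma'+o(\LL)$, where
$$
\Sigma':=\sum_{p\in\mc P}\ \sum_{x=(0,m,\bl)}\ \sum_{x'=(1,m',\bl')}\Big(1_{p|m}-\frac1p\Big)T_p(x,x')F(v)G(v').
$$
Moreover, the absolute values of the contributions of the edges to $\Sigma'$ add up to $O(\LL)$.
\end{lem}

\begin{proof}
Note that $p|m$ if and only if $p|n$. Fix $p$ and $n\in pI$. Once $e$ and the common entries are chosen, $m$ and $m'$ are determined, and \eqref{eq:V1} leaves $O(\LL^2)$ choices for the two remaining entries of each list. So the edges over $(p,n)$ have total weight $O(1/(pX))$, which gives the second claim.

Call $(p,n)$ \emph{regular} if each of $n$ and $n+ph$ has between $\LL'-\LL^{2/3}$ and $\LL'+\LL^{2/3}$ prime factors in $\mc Q$, none of them repeated. By the Tur\'an--Kubilius inequality, there are $o(pX)$ irregular $n\in pI$, of which $o(X)$ are multiples of $p$. These contribute $o(\LL)$ to both $\Sigma$ and $\Sigma'$.

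If $(p,n)$ is regular, then every edge over it satisfies
$$
F(v)G(v')\prod_{i\in e}a_{\ell_i}b_{\ell'_i}=F(n)G(n+ph).
$$
There are $J^2$ choices of $e$, and $(1+o(1))(\LL')^4$ choices of the entries at $e$ in the two lists. By Lemma \ref{lem:good}, the choices of common entries that make both lists good have $\nu$-measure $1-o(1)$. For these, \eqref{eq:V1} and \eqref{eq:V2} hold automatically. The edges over $(p,n)$ therefore have total weight $(1+o(1))/(pX)$, as required.
\end{proof}

\begin{lem}\label{lem:rows}
Let $x$ be a vertex and $p\in\mc P$. If $C_1$ is large enough, the edges at $x$ with prime $p$ have total weight at most $\varpi(x)$. Those for which $m'-m$ lies in a given class modulo a given $p'\in\mc P\setminus\{p\}$ have total weight at most $\varpi(x)/k$.
\end{lem}

\begin{proof}
Let $\bl$ and $v$ belong to $x$, which may lie on either side. Given $e$, the integer at the other endpoint is determined, and by \eqref{eq:V1} there are $O(\LL^2)$ possible lists there. By \eqref{eq:kappa}, each $e$ therefore contributes $O(\nu(\bl)/(|v|J^2))$.

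By \eqref{eq:edge} we have $\log\ell_e=y+O(1)$, where $y:=\log(pX/|v|)\ge\log(X/|v|)$. The smaller entry at $e$ can be chosen in at most $2J$ ways. The logarithm of the larger one then lies in an interval of bounded length above $y/2-O(1)$. By (b), there are $O(J^2/(y\LL))$ possible pairs $e$, which gives the first claim.

For the second, $m'-m=ph\Pi(\bl)/\ell_e$ and $p'\nmid ph\Pi(\bl)$. So the class of $\ell_e$ modulo $p'$ is determined, and by (c) there are at most $32$ possible pairs. Their total contribution is
$$
\ll\frac{\nu(\bl)}{|v|J^2}\ll\varpi(x)\frac{\LL L^4}{J^2}=o\Big(\frac{\varpi(x)}k\Big).\qedhere
$$
\end{proof}

\subsection{Localisation to short progressions}
\begin{proof}[Proof of Proposition \ref{prop:dec}]
For $m_0\in\mb Z$, let $V(m_0)$ be the set of vertices with $m=m_0+jh$ for some $1\le j\le D$. It is empty unless $|m_0|\le2XD$. Every vertex lies in $D$ of these sets. Every edge lies in $D-pu$ of them, and $pu\le\exp(L^2+2JL^4)\le D^{1/2}$.

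Let $\tilde A(m_0)$ be the matrix of Lemma \ref{lem:sym} formed from the restrictions of the $T_p$ to $V(m_0)$, with $\pi_p(x):=jh$ and $r_p:=-m_0$. Thus $\xi_p(x)=1_{p|m}$ and $\Delta(x)=\varpi(x)(\LL+\omega_{\mc P}(v))$. By Lemma \ref{lem:lift},
\begin{equation}\label{eq:windows}
|\Sigma|\le\frac1D\sum_{m_0}\|\tilde A(m_0)\|\sum_{x\in V(m_0)}\Delta(x)+o(\LL).
\end{equation}
Summing over the lists first, and then over $v$ in the range \eqref{eq:V2}, we find that
\begin{equation}\label{eq:mass}
\sum_x\Delta(x)\ll\sum_v\frac{\LL+\omega_{\mc P}(v)}{\LL|v|\log(X/|v|)}\ll\LL.
\end{equation}
We also have the crude bound $\sum_{x\in V(m_0)}\Delta(x)\le D^2/X$. It therefore suffices to prove that
\begin{equation}\label{eq:trace}
\sum_{|m_0|\le2XD}\tr\tilde A(m_0)^{2k}\le XD^{O(1)}\LL^{-k/4}.
\end{equation}
Indeed, since $D=2^k$, this shows that $\|\tilde A(m_0)\|>\LL^{-1/10}$ for at most $XD^{O(1)}\LL^{-k/20}\le XD^{-2}$ values of $m_0$. These contribute $O(1/D)$ to \eqref{eq:windows}, and by \eqref{eq:mass} the other values contribute $O(\LL^{9/10})$.

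To prove \eqref{eq:trace}, index $\tilde A(m_0)$ by the triples $(\sigma,j,\bl)$, with zero rows and columns for the triples that are not vertices. There are at most $D^2$ indices. The matrix depends on $m_0$ in two ways. The first is through the \emph{size data}: the condition \eqref{eq:V2}, the values $v^*$ in that range, and the conditions $m/u\in pI$. The second is through the relations $\ell\,|\,m_0+jh$ with $\ell\in\mc P\cup\mc Q$.

Split $[-2XD,2XD]$ into $D^{O(1)}$ intervals on each of which the size data are constant, and fix one of them. Keep its size data, but replace the residues of $m_0$ by independent uniform ones. The proof of Lemma \ref{lem:rows} still applies, since it used $v$ only as a real number and used the residues only through \eqref{eq:V1}. So after conditioning on the residues modulo the primes of $\mc Q$, hypotheses (ii) and (iii) of Lemma \ref{lem:sym} hold, and (i) holds by \eqref{eq:edge}. The expected value of $\tr\tilde A^{2k}$ in this model is thus at most $D^{O(1)}\LL^{-k/4}$.

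Finally, the trace is a sum of at most $D^{4k}$ products of $2k$ entries. Each product is bounded by $1$, and involves the prime divisors of at most $2k$ of the integers $m_0+jh$. By Lemma \ref{lem:brun}, returning from the model to the integers costs in total
$$
D^{4k+O(1)}\big(Xe^{-k^3}+X^{1/2}\big)\ll X\LL^{-k/4}.
$$
This proves \eqref{eq:trace}.
\end{proof}

\section{Proofs of the main theorems}
\subsection{From correlations to mean values}
We need a version of the Matom\"aki--Radziwi\l\l\ theorem that holds for every modulus. It is proved in the appendix.

\begin{prop}\label{prop:MR}
Let $X\to\infty$ along a sequence, and let $f\in\mc M$, $1\le q\ll X$ and $e^L\le P\le e^{L^2}$ depend on the term of the sequence. Suppose that for all fixed $d$ and $C$, the function $f$ is eventually not $(dq,C)$-pretentious at scale $X$. Put $U:=PX$. Then for fixed $K>0$ and $w\in C_c^\infty(0,\infty)$,
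$$
\int_{\substack{0\le\theta\le1\\ \|q\theta\|\le K/P}}\Big|\sum_nf(n)w(n/U)e(n\theta)\Big|^2d\theta=o(U).
$$
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:corr} assuming Proposition \ref{prop:MR}]
Suppose the theorem fails for some $\delta,r,s$. Then there is a sequence of counterexamples along which, for all fixed $d$ and $C$, the function $f$ is eventually not $(d|h|,C)$-pretentious at scale $X$. In particular $X\to\infty$.

Put $F(n):=1_{r|n}f(n/r)$ and $G(n):=1_{s|n}\bar{f(n/s)}$. The sum in the theorem is $\sum_{n\in rI}F(n)G(n+h)$. Discard the terms with $|n|\le\delta X/8$ or $|n+h|\le\delta X/8$. This leaves at most three intervals. So there is a new interval $I$, on which $|x|\asymp|x+h|\asymp X$, such that
$$
\mc C:=\sum_{n\in I}F(n)G(n+h)\quad\text{satisfies}\quad|\mc C|\gg X.
$$
Changing the signs of $n$ and $h$ if necessary, and passing to a subsequence, we may assume that $I\subset(0,\infty)$ and that the endpoints of $I/X$ converge.

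The standard upper bound for non-negative multiplicative functions \cite[Thm.~III.3.5]{Ten} gives
$$
X\ll\sum_{n\le X}|f(n)|\ll X\exp\Big(-\sum_{p\le X}\frac{1-|f(p)|}p\Big),
$$
so that $\sum_{p\in\mc P}|f(p)|^2/p=\LL+O(1)$. For $p\in\mc P$, multiplicativity gives
$$
\sum_{n\in pI}F(n)G(n+ph)1_{p|n}=|f(p)|^2\mc C+O(X/p).
$$
Hence, by Proposition \ref{prop:dec},
\begin{equation}\label{eq:avg}
\Big|\sum_{p\in\mc P}\frac1{p^2}\sum_{n\in pI}F(n)G(n+ph)\Big|\gg X\LL.
\end{equation}

Fix a small $\eta>0$. Restore the primes dividing $h$ and split the range of $p$ into intervals $(P,(1+\eta)P]$, discarding an incomplete last one; this costs $o(X)$. In each interval we replace $p^{-2}$ by $P^{-2}$, and $1_{pI}(n)$ by $w(n/(PX))$ for a fixed $w\in C_c^\infty(0,\infty)$ with $0\le w\le1$. For suitable $w$ the total error is $O(\eta X\LL)$. The contribution of one interval is then
\begin{equation}\label{eq:circle}
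\frac1{P^2}\int_0^1\hat F(\theta)\hat G(-\theta)\sum_{P<p\le(1+\eta)P}e(ph\theta)\,d\theta,
\end{equation}
where $\hat F(\theta):=\sum_mf(m)w(rm/(PX))e(mr\theta)$ and $\hat G(\theta):=\sum_{|n|\ll PX}G(n)e(n\theta)$.

Let $\pi_P$ be the number of primes in the interval. By Vinogradov's estimate and the Siegel--Walfisz theorem \cite[Chs.~5, 13]{IK}, there are $d$ and $K$, depending only on $\eta$, such that the sum over $p$ is at most $\eta\pi_P$ in modulus unless $\|dh\theta\|\le K/P$. The map $\theta\mapsto r\theta$ preserves measure on $\mb R/\mb Z$, and sends these exceptional $\theta$ into the set $\|dh\theta\|\le rK/P$. So by Proposition \ref{prop:MR}, the integral of $|\hat F|^2$ over them is $o(PX)$, uniformly in $P$.

By Cauchy--Schwarz and Parseval, \eqref{eq:circle} is therefore $\ll(\eta+o(1))X\pi_P/P$. Summing over the intervals bounds the left side of \eqref{eq:avg} by $O((\eta+o(1))X\LL)$. This is a contradiction when $\eta$ is small.
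\end{proof}

\subsection{Proofs of Theorems \ref{thm:bil} and \ref{thm:gauss}}
We use an $\ell^2$ form of the orthogonality argument of Daboussi and K\'atai \cite{Kat}. The factor $g$ is removed by Cauchy--Schwarz, and Poisson summation turns what remains into correlations of $f$.

\begin{proof}[Proof of Theorem \ref{thm:bil}]
Write $S(n):=\sum_{m\le M}f(m)e(\alpha mn)$ and $Z:=N\sqrt{M\mc N}$. An interval of length $M$ contains at most $\mc N$ integers $h$ for which $h\alpha$ lies in a given arc of length $1/N$. Hence, for $R\ge1$ and $K\ge0$,
\begin{equation}\label{eq:count}
\sum_{\substack{|h|\le RM\\ N\|h\alpha\|\ge K}}(1+N\|h\alpha\|)^{-2}\ll\frac{R\mc N}{1+K}.
\end{equation}
For any $W\in C_c^\infty(\mb R)$, Poisson summation gives
\begin{equation}\label{eq:poisson}
\sum_nW(n/N)e(nh\alpha)\ll_WN(1+N\|h\alpha\|)^{-2}.
\end{equation}
Together these show that $\sum_{n\le N}|S(n)|^2\ll NM\mc N$, which is also the proof of \eqref{eq:vino}. So changing $g$ on $[1,N]$ by a function of mean square $\eta^2$ changes $\sum_{n\le N}g(n)S(n)$ by $O(\eta Z)$.

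Let $R_1$ be large in terms of $\delta$, let $r,s$ denote primes at most $R_1$, and put $H:=\sum_r1/r$. By the Tur\'an--Kubilius inequality, $g(n)-H^{-1}\sum_{r|n}g(r)g(n/r)$ has mean square $O(1/H)$ on $[1,N]$ once $N$ is large. Choose a smooth $0\le W\le1_{[0,1]}$ that is close enough to $1_{[0,1]}$ in terms of $\delta$. Then
\begin{equation}\label{eq:katai}
\frac{\delta Z}2\le\frac1H\sum_{R}|\Sigma_R|,\qquad\Sigma_R:=\sum_{n\le N/R}g(n)\sum_{R<r\le2R}g(r)W(rn/N)S(rn),
\end{equation}
where $R$ runs over the powers of $2$ in $[1,R_1)$. By Cauchy--Schwarz,
$$
|\Sigma_R|^2\le\frac NR\sum_{R<r,s\le2R}\ \sum_{|h|\le R_1M}|\mc C_{r,s}(h)|\,\Big|\sum_nW(rn/N)W(sn/N)e(nh\alpha)\Big|,
$$
where
$$
\mc C_{r,s}(h):=\sum_{\substack{1\le m,m'\le M\\ sm'-rm=h}}f(m)\bar{f(m')}.
$$
We always have $|\mc C_{r,s}(h)|\le M$, and $|\mc C_{r,s}(0)|\le M/R$ if $r\ne s$. So the terms with $h=0$ contribute $O(N^2M/R)$.

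Let $\e>0$, and suppose that $|\mc C_{r,s}(h)|\le\e M$ for all $r,s$ and all $h\ne0$ with $N\|h\alpha\|\le1/\e$. By \eqref{eq:count} and \eqref{eq:poisson}, the terms with $h\ne0$ then contribute $O_{R_1,W}(\e Z^2)$. Now \eqref{eq:katai} gives
$$
\delta\ll\frac1H\sum_RR^{-1/2}+O_{R_1,W}(\sqrt\e)\ll\frac1H+O_{R_1,W}(\sqrt\e),
$$
which is false if $R_1$ is large and then $\e$ is small in terms of $\delta$.

Hence there are $r,s\le R_1$ and $1\le|h|\le R_1M$ with $\|h\alpha\|\le1/(\e N)$ and $|\mc C_{r,s}(h)|>\e M$. The conditions $1\le m,m'\le M$ restrict $m$ to an interval. Theorem \ref{thm:corr} with $X=R_1M$ now gives the result, with $q=d|h|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gauss}]
For bounded $N$ we may take $q=1$. Otherwise apply Theorem \ref{thm:bil} with $\alpha=1/N$ and both lengths equal to $N-1$, so that $\mc N\le5$. The conditions $q\ll_\delta N$ and $\|q/N\|\ll_\delta1/N$ say that $q=iN+j$ with $i,j\ll_\delta1$.
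\end{proof}

\subsection{Proofs of Corollaries \ref{cor:liou} and \ref{cor:dil}}
\begin{proof}[Proof of Corollary \ref{cor:liou}]
Let $\chi$ be a character modulo $q$, let $q(1+|t|)\le N^2$, and put $z:=\exp(\sqrt{\log N})$. The zero-free half-plane of \cite{QRH} and the explicit formula give
$$
\sum_{z<p\le N}\frac{\bar\chi(p)}{p^{1+it}}=1_{\chi=\chi_0}\int_z^N\frac{dx}{x^{1+it}\log x}+O(1).
$$
The real part of the integral is bounded below by an absolute constant. Since $f(p)=-1$, the sum in \eqref{eq:pret} at scale $N$ is at least $\frac12\log\log N-O(1)$. The claim follows from Theorem \ref{thm:gauss}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:dil}]
We may assume that $N$ and $X$ are large.

(a) By orthogonality, the left side of the hypothesis equals
$$
N-1+\sum_{bm'\equiv bm}f(m)\bar{f(m')}-2\,\mathrm{Re}\Big(\bar z\sum_{m'\equiv bm}f(m)\bar{f(m')}\Big),
$$
where $1\le m,m'<N$ and the congruences are modulo $N$. Write them as $bm'-bm=iN$ and $m'-bm=iN$, with $|i|<b$. Keeping only $i=0$ in the two sums gives at least $2(N-1)-2N/b$. So one of the sums with $i\ne0$ is $\gg\delta N/b$ in modulus, and Theorem \ref{thm:corr} applies with $X=bN$.

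(b) Repeat the argument leading to \eqref{eq:katai}, with $f(n+h)1_{n\le X}$ in place of $W(n/N)S(n)$ and $X$ in place of both $N$ and $Z$. After Cauchy--Schwarz, the terms with $r=s$ contribute $O(X^2/R)$. So there are distinct primes $r,s\ll_\delta1$ such that
$$
\Big|\sum_{n\le X/\max(r,s)}f(sn+h)\bar{f(rn+h)}\Big|\gg_\delta X.
$$
The pairs $(m,m')=(sn+h,rn+h)$ with $n\in\mb Z$ are exactly the solutions of $sm'-rm=(s-r)h$. Theorem \ref{thm:corr} again applies.
\end{proof}

\section*{Appendix: Multiplicative functions in short arithmetic progressions}
Here we prove Proposition \ref{prop:MR}. The method is that of Matom\"aki and Radziwi\l\l\ \cite{MR}, which Klurman, Mangerel and Ter\"av\"ainen \cite{KMT} adapted to progressions. To avoid exceptional moduli we extract two large prime factors, as in the proof of Hal\'asz's theorem by Granville, Harper and Soundararajan \cite{GHS}.

\subsection*{Reduction to Dirichlet polynomials}
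Let $b(n)$ be the largest divisor of $n$ composed of primes dividing $q$. For fixed $W$, replacing $q$ and $K$ by $W!q$ and $W!K$ only enlarges the domain of integration. After this change, the proportion of $n\ll U$ with $b(n)\nmid q$ is at most $\sum_{p|q}p^{-1-v_p(q)}$, which tends to $0$ as $W\to\infty$. Also, $\log b(n)$ has mean $O(\log\log X)$. By Parseval's identity, it therefore suffices to treat, for each fixed $W$, the coefficients
$$
F(n):=f(n)w(n/U)1_{b(n)|q}1_{b(n)\le X^{1/100}}.
$$

Choose $\psi\in C_c^\infty(\mb R)$ whose Fourier transform is non-negative, and at least $1$ on $[-K,K]$. By Poisson summation, our integral is at most
$$
\frac1P\sum_{n\equiv n'\ (\mathrm{mod}\ q)}F(n)\bar{F(n')}\,\psi\Big(\frac{n-n'}{qP}\Big).
$$
Put $Y:=X/q\gg1$, $x:=\log(n'/U)$ and $y:=Y\log(n/n')$. The last factor is $\psi(Ye^x(e^{y/Y}-1))$, and $x,y\ll1$ in all non-zero terms. After inserting a fixed smooth cutoff in $(x,y)$, this factor has derivatives bounded uniformly in $Y$. Fourier inversion in $(x,y)$ and the inequality $|zz'|\le|z|^2+|z'|^2$ then give the bound
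$$
\ll\frac1{PY}\int_{\mb R}\sum_{a\ (\mathrm{mod}\ q)}\Big|\sum_{n\equiv a\ (\mathrm{mod}\ q)}F(n)n^{-it}\Big|^2\frac{dt}{(1+|t|/Y)^2}.
$$
By the mean value theorem of Montgomery and Vaughan \cite{MV}, the sum over $a$ has integral $O(U^2/q)=O(UPY)$ on every interval of length $Y$. So it is enough to show that its integral over $|t|\le K'Y$ is $o(U^2/q)$, for each fixed $K'$.

In a class $a$ with $(a,q)=b$, the non-zero terms have $n=bv$ with $(v,q)=1$. Put
$$
V:=U/b,\qquad q':=q/b,\qquad\rho:=\varphi(q)/q,\qquad\rho':=\varphi(q')/q',
$$
so that $\rho'\ge\rho\gg1/\log\log X$. For $\chi$ modulo $q'$, define
$$
\mc D(\chi,t):=\frac1V\sum_{(v,q)=1}f(v)w(v/V)\bar\chi(v)v^{-it}.
$$
For a set $\mc E$ of pairs $(\chi,t)$, let $\int_{\mc E}$ denote summation over $\chi$ and integration over $t$. Let $\mc E_0$ be the set of all pairs with $|t|\le K'Y$. By orthogonality, the classes with $(a,q)=b$ contribute at most $U^2(qb\rho')^{-1}\int_{\mc E_0}|\mc D|^2$. Since $\sum_{b|q}1/b\le1/\rho$, it remains to prove that
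\begin{equation}\label{eq:goal}
\int_{\mc E_0}|\mc D|^2=o(\rho\rho'),\qquad\text{uniformly for } b|q,\ b\le X^{1/100}.
\end{equation}

\subsection*{Mean value estimates}
Call $\mc E$ \emph{short} if its values of $t$ lie in an interval of length $O(Y)$, and \emph{sparse} if in addition it has measure at most $X^{o(1)}$. Fix a smooth $\Psi$ with $1_{[0.9,1.1]}\le\Psi\le1_{[0.8,1.2]}$, and put
$$
R(\chi,t):=\sum_{(v,q)=1}\frac{f(v)\bar\chi(v)}{v^{1+it}}\Psi\Big(\frac{\log v}{\log X}\Big).
$$

\begin{lem}\label{lem:mv}
Let $\mc G(\chi,t)=\sum_vc_v\bar\chi(v)v^{-1-it}$ be a Dirichlet polynomial.\\
(a) If $\mc E$ is short and $c_v$ is supported on $v\ge X/b$, then $\int_{\mc E}|\mc G|^2\ll\rho'\sum|c_v|^2/v$.\\
(b) Let $Q\in\mb N$, $T\ge1$ and $z\ge2$. If $c_v$ is supported on integers $v\ge QTz^3$ with no prime factor below $z$, then for any $t_0$,
$$
\sum_{\chi\ (\mathrm{mod}\ Q)}\int_{|t-t_0|\le T}|\mc G(\chi,t)|^2dt\ll\frac1{\log z}\sum_v\frac{|c_v|^2}v.
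$$
(c) If $\mc E$ is sparse, then $\int_{\mc E}|R|^2\ll\rho^2\log X$.\\
(d) We have $R(\chi,t)=o(\rho\log X)$, uniformly in $\chi$ and $|t|\ll Y$.
\end{lem}

\begin{proof}
(a) Use orthogonality, and apply \cite{MV} in each class modulo $q'$. This gives the bound $\varphi(q')\sum_v(Y+v/q')|c_v|^2v^{-2}$, and $v/q'\ge Y$.

(b) By orthogonality and Gallagher's lemma, the left side is
$$
\ll\varphi(Q)T\sum_{(v,Q)=1}\frac{|c_v|^2}{v^2}\,|\{v'\equiv v\ (\mathrm{mod}\ Q):\ |v'-v|\ll v/T,\ c_{v'}\ne0\}|.
$$
By Selberg's sieve the cardinality is $O(v/(T\varphi(Q)\log z))$.

(c) We follow the duality argument of Hal\'asz and Montgomery. For two points of $\mc E$ put
$$
\mc K:=\sum_{(v,q)=1}\frac{\bar\chi\chi'(v)}{v^{1+i(t-t')}}\Psi\Big(\frac{\log v}{\log X}\Big).
$$
Apply Mellin inversion, move the contour to the critical line of the $L$-function modulo $q$, and use the convexity bound. Since $v\ge X^{0.8}$ and $q(1+|t-t'|)\ll X$, we obtain
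$$
\mc K\ll\frac{1_{\chi=\chi'}\,\rho\log X}{(1+|t-t'|\log X)^2}+X^{-1/10}.
$$
As $\mc E$ is sparse, the integral of $|\mc K|$ over either point is $O(\rho)$. Expanding one factor $R$ and applying Cauchy--Schwarz in $v$ now gives
$$
\Big(\int_{\mc E}|R|^2\Big)^2\ll\rho\log X\int_{\mc E}\int_{\mc E}|R(\chi,t)R(\chi',t')\mc K|\ll\rho^2\log X\int_{\mc E}|R|^2.
$$

(d) By Fourier inversion of $e^y\Psi(y)$, $R(\chi,t)$ is the integral, against a fixed Schwartz function of $\xi$, of the series
$$
\sum_{(v,q)=1}\frac{f(v)\bar\chi(v)}{v^{1+1/\log X+it'}}\ll\rho\log X\exp\Big(-\sum_{p\le X,\ p\nmid q}\frac{1-\mathrm{Re}\,f(p)\bar\chi(p)p^{-it'}}p\Big),
$$
where $t':=t+\xi/\log X$. For $|\xi|\le\log X$ we have $|t'|\ll Y$, so the exponential is $o(1)$ by hypothesis. The remaining $\xi$ contribute $o(\rho\log X)$ trivially.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:MR}]
We prove \eqref{eq:goal}. Fix $0<\e<1/100$. Let $\mc R_1,\mc R_2,\mc R_3$ be the sets of primes not dividing $q$ in the intervals
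$$
\big(e^{(\log\log X)^2},e^{(\log\log X)^3}\big],\qquad(X^{\e^3},X^{\e^2}],\qquad(X^{\e^2},X^\e],
$$
respectively. Put
$$
H_i:=\sum_{p\in\mc R_i}\frac1p,\qquad A_i(\chi,t):=\frac1{H_i}\sum_{p\in\mc R_i}\frac{f(p)\bar\chi(p)}{p^{1+it}}.
$$
Then $|A_i|\le1$, $H_1\to\infty$, and $H_2,H_3=\log(1/\e)+o(1)$.

For $(d,q)=1$, the number of multiples of $d$ up to $x$ that are coprime to $q$ is $\rho x/d+O(X^{o(1)})$. Expanding the squares, we deduce that among the $v\ll V$ coprime to $q$, the functions
$$
1-\frac{\omega_{\mc R_1}(v)}{H_1}\qquad\text{and}\qquad1-\frac{\omega_{\mc R_2}(v)\omega_{\mc R_3}(v)}{H_2H_3}
$$
have mean square $o(1)$ and $O(1/\log(1/\e))$, respectively. Multiples of $p^2$ with $p\in\mc R_i$ are negligible. Define $\mc D_1$ and $\mc D_2$ by replacing $f(v)$ in $\mc D$ with
$$
\frac1{H_1}\sum_{\substack{p_1v'=v\\ p_1\in\mc R_1}}f(p_1)f(v')\qquad\text{and}\qquad\frac1{H_2H_3}\sum_{\substack{p_2p_3v'=v\\ p_i\in\mc R_i}}f(p_2)f(p_3)f(v').
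$$
By Lemma \ref{lem:mv}(a),
\begin{equation}\label{eq:TK}
\int_{\mc E_0}|\mc D-\mc D_1|^2=o(\rho\rho'),\qquad\int_{\mc E_0}|\mc D-\mc D_2|^2\ll\frac{\rho\rho'}{\log(1/\e)}.
\end{equation}
Write $xw(x)=\int\tilde w(\tau)x^{-i\tau}d\tau$, where $\tilde w$ is a Schwartz function. Then
\begin{align*}
\mc D_1(\chi,t)&=\int\tilde w(\tau)V^{i\tau}(A_1R_1)(\chi,t+\tau)\,d\tau,\\
\mc D_2(\chi,t)&=\int\tilde w(\tau)V^{i\tau}(A_2A_3R)(\chi,t+\tau)\,d\tau,
\end{align*}
where $R_1$ is defined like $R$, with the weight $\Psi$ replaced by the condition $X/b\le v\le X^2$.

Let $\mc T\subseteq\mc E_0$ be the set on which $\int|\tilde w(\tau)||A_1(\chi,t+\tau)|^2d\tau>(\log X)^{-2}$. By Cauchy--Schwarz and Lemma \ref{lem:mv}(a) applied to $R_1$,
\begin{equation}\label{eq:offT}
\int_{\mc E_0\setminus\mc T}|\mc D_1|^2\ll\frac1{\log X}=o(\rho\rho').
\end{equation}
To see that $\mc T$ is sparse, take $m:=\lceil\log X/(\log\log X)^2\rceil$. The coefficients $c_v$ of $A_1^m$ are supported on $v\ge X$, and satisfy $|c_v|\le m!$ and $\sum|c_v|/v\le1$. So $\int_{\mc E}|A_1|^{2m}\ll m!$ for every short $\mc E$. By H\"older's inequality, $\mc T$ has measure at most $m!\,(\log X)^{O(m)}=X^{o(1)}$.

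On $\mc T$ we use $\mc D_2$. Apply Lemma \ref{lem:mv}(b) with $Q=T=1$ and $z=X^{\e^3}$, absorbing $\chi$ into the coefficients. This gives $\int|\tilde w(\tau)||A_3(\chi,t+\tau)|^2d\tau\ll_\e1/\log X$. By Cauchy--Schwarz,
\begin{equation}\label{eq:onT}
\int_{\mc T}|\mc D_2|^2\ll_\e\frac1{\log X}\int|\tilde w(\tau)|\Big(\int_{\mc T+\tau}|A_2R|^2\Big)d\tau,
\end{equation}
where $\mc T+\tau$ is the translate in $t$, which is again sparse.

Fix $0<\eta<1$. By Lemma \ref{lem:mv}(c), the range $|\tau|>1/\eta$ and the points with $|A_2|\le\eta$ together contribute $O_\e(\eta\rho^2)$ to \eqref{eq:onT}. Next, apply Lemma \ref{lem:mv}(b) to the $\lceil2\e^{-3}\rceil$-th power of $A_2$, with $Q=q'$ and $T\asymp Y$. It shows that the points of a short set with $|A_2|>\eta$ have measure $O_{\e,\eta}(1/\log X)$. By Lemma \ref{lem:mv}(d), their contribution for $|\tau|\le1/\eta$ is $o(\rho^2)$. As $\eta$ is arbitrary, $\int_{\mc T}|\mc D_2|^2=o(\rho^2)$ for each fixed $\e$.

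Combining this with \eqref{eq:TK} and \eqref{eq:offT}, and letting $\e\to0$, we obtain \eqref{eq:goal}.
\end{proof}

\end{document}
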